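\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\head}[1]{\par\vspace{3mm}\noindent{\bf #1}}
\newcommand{\gap}{\par\vspace{3mm}}
\newcommand{\qed}{\hfill$\Box$\par}

\begin{document}

\title{A Polynomial Normal Form for Blow-Up\\ in the Nonlinear Heat Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how the blow-up of nonnegative solutions of $u_t=u_{xx}+u^p$ depends on the initial data. Near any datum that blows up, we construct a coordinate whose values are polynomials. The blow-up time is the minimum of the polynomial, the blow-up points are the points where it is attained, and the profile at each point is given by the order of the minimum. Hence all data with a given list of profiles form a topological submanifold; we find its codimension and the lists that occur near it. For data that are exponentials of polynomials the correspondence is global: any time, finite set of points and choice of orders is realized by exactly one monic polynomial of the appropriate degree.
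\end{abstract}

\section{Introduction}

Consider the initial value problem
\begin{equation}\label{nlh}
u_t=u_{xx}+u^p,\qquad u(\cdot,0)=u_0,
\end{equation}
where $p>1$, $x\in\R$, and $u_0$ lies in the cone $X$ of nonnegative continuous functions vanishing at infinity, with the sup norm. Let $T(u_0)\le\infty$ be the existence time of the solution. If it is finite, $u$ becomes unbounded near finitely many points, the blow-up points. Our aim is to describe how the time, the points, and the shape of $u$ around them vary with $u_0$.

The possible shapes are known. Put $\beta=\frac1{p-1}$ and $\kappa=\beta^\beta$, so that
\[
U_T(t)=\kappa(T-t)^{-\beta}
\]
is the $x$-independent solution that blows up at time $T$. Herrero and Vel\'azquez \cite{HV1,HV2,HV3} showed that every blow-up point $a$ has an {\it order}, an integer $k\ge1$ such that, for some $b>0$ and locally uniformly in $\xi$,
\begin{equation}\label{profile}
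\lim_{t\uparrow T}\,(T-t)^\beta u(a+\ell_k(t)\xi,t)=(p-1+b\xi^{2k})^{-\beta}.
\end{equation}
Here $T=T(u_0)$ and
\begin{equation}\label{ell}
\ell_1(t)=\big((T-t)|\log(T-t)|\big)^{1/2},\qquad \ell_k(t)=(T-t)^{1/2k}\quad(k>1).
\end{equation}
We record the blow-up points $a_i$ and their orders $k_i$ in the formal sum
\[
D(u_0)=\sum_i k_i[a_i],
\]
called the {\it blow-up divisor}. Its degree is $\sum k_i$. Divisors are compared coefficientwise, and divisors of degree $j$ converge as unordered $j$-tuples of points.

Which divisors occur, and for which data? Bricmont and Kupiainen \cite{BK} proved that every order occurs (for $k=2$ see also \cite{HV2}). They take $T$ small and data close to the profile, and show that some choice of $2k$ parameters leads to blow-up of order $k$ at $(0,T)$. In this sense their data form a set of codimension $2k$. The construction has since been redone with modulation \cite{DNZ} and extended to several dimensions \cite{MZ3,Du}; finite-codimensional stability of even flat profiles is discussed in \cite[Sect.~2.5]{W}. Merle \cite{M} prescribed a finite set of blow-up points. All these results concern specially prepared data. For general data, blow-up at a single point of order $1$ is stable \cite{MZ1,FMZ} and generic \cite{HV4}. For the other divisors we know of no description of the set of all data that produce them, nor of the full list of behaviours of nearby solutions.

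We give such a description here, for every divisor and with no smallness assumption. In the renormalization group language of \cite{BK}, the profile of order $k$ is a fixed point with $2k$ relevant directions, and we are asking for the phase diagram in those directions. The answer is that of Landau theory: up to a homeomorphism, blow-up is the minimization of a polynomial.

\gap
To state the results, let $\cP_m$ be the space of real polynomials of degree less than $m$, with a fixed norm $|\cdot|$, and let $\cQ_n=x^{2n}+\cP_{2n}$. For $Q\in\cQ_n$ put $D^*(Q)=\sum k_i[a_i]$, where the $a_i$ are the real zeros of $Q-\min Q$ and the $2k_i$ are their multiplicities. For $D=\sum k_i[a_i]$ put
\[
\Pi_D(x)=\prod_i(x-a_i)^{2k_i}.
\]

\head{Theorem 1.} {\it Let $\bar u_0\in X$ blow up at time $\bar T$ with a divisor $\bar D$ of degree $n$. Fix $2n$ points at which $\bar u_0>0$, and let $X_0$ be the set of functions in $X$ that agree with $\bar u_0$ at these points. There are neighbourhoods $\mathcal U$ of $\bar u_0$ in $X$, $\mathcal V$ of $\bar Q=\bar T+\Pi_{\bar D}$ in $\cQ_n$, and $\mathcal G$ of $\bar u_0$ in $X_0$, and a homeomorphism $u_0\mapsto(Q,g)$ of $\mathcal U$ onto $\mathcal V\times\mathcal G$, taking $\bar u_0$ to $(\bar Q,\bar u_0)$, such that}
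\begin{equation}\label{normal}
T(u_0)=\min Q,\qquad D(u_0)=D^*(Q).
\end{equation}

For a list ${\bf k}=(k_1,\dots,k_r)$ of positive integers, let $\cM_{\bf k}$ be the set of all $u_0\in X$ that blow up at exactly $r$ points, with orders $k_1,\dots,k_r$ from left to right. We call $\cM\subset X$ a submanifold of codimension $d$ if, near each point of $\cM$, the pair $(X,\cM)$ is homeomorphic to $(\R^d\times Y,\{0\}\times Y)$ for some metric space $Y$.

\head{Corollary.} {\it Let $n=k_1+\dots+k_r$.

{\rm(a)} $\cM_{\bf k}$ is a submanifold of codimension $2n-r-1$. The subset on which the blow-up time and points are prescribed is a submanifold of codimension $2n$.

{\rm(b)} A point of $\cM_{\bf k}$ lies in the closure of $\cM_{\bf l}$ if and only if ${\bf l}$ can be cut into $r$ consecutive blocks, some possibly empty, such that the sum of the $i$-th block is at most $k_i$.}

\head{Remark 1.} For $r=1$ the codimension is $2k$ if the time and the point are fixed, and $2k-2$ otherwise. So the count of \cite{BK} is exact, and it holds at every datum with this behaviour. The parameters in Theorems 1 and 2 of \cite{BK} are moreover unique among those that give data in $X$. Indeed, two such data differ by a positive function times an element of $\cP_{2k}$, and Lemma 4 below applies.

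\head{Remark 2.} The Corollary shows that $\cM_{(1)}$ is open and dense in the set of data that blow up, which recovers stability and genericity. It also settles every other case. For example, the lists found arbitrarily close to a point of $\cM_{(3)}$ are precisely $(3)$, $(2)$, $(1)$, $(2,1)$, $(1,2)$, $(1,1)$ and $(1,1,1)$.

\head{Remark 3.} We make no claim that the homeomorphism is differentiable. The proof uses Sturm's theorem and is one-dimensional. It does not cover the sign-changing data and perturbed equations allowed in \cite{BK}.

\gap
Our second result shows that the normal form holds in the large for the explicit data
\begin{equation}\label{expdata}
u_0(x)=\exp\big(-x^{2n}-P(x)\big),\qquad P\in\cP_{2n}.
\end{equation}

\head{Theorem 2.} {\it Let $n\ge1$. There is a homeomorphism $P\mapsto Q$, from the set of all $P\in\cP_{2n}$ for which the solution with data \eqref{expdata} blows up onto the set of all strictly positive $Q\in\cQ_n$, such that \eqref{normal} holds.

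In particular, given any $T>0$, any distinct points $a_1,\dots,a_r$ and any positive integers $k_i$ with sum $n$, there is exactly one $P\in\cP_{2n}$ for which the solution blows up at time $T$, exactly at the points $a_i$, with order $k_i$ at $a_i$.}

\head{Remark 1.} Thus every divisor occurs, at every time. If $D$ has degree $j<n$, the polynomials $P$ that give the time $T$ and the divisor $D$ form an open cell of dimension $2(n-j)$. They correspond to $Q=T+\Pi_DQ'$ with $Q'\in\cQ_{n-j}$ strictly positive.

\head{Remark 2.} When there is a single blow-up point, the limit \eqref{profile} is uniform on $\R$, as it is in \cite{BK}; see the remark after the proof of Lemma 2. Theorem 2 therefore contains a new proof that each order occurs in that sense. It uses no approximate solution.

\section{Formulation in terms of zeros}

In this section we collect the known results that we use, and then explain how the proof works. We write $\tau=T-t$, and $C$ denotes a constant that may change from line to line. The blow-up variables at a point $a$ are
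\[
w_a(y,s)=\tau^\beta u(a+y\sqrt\tau,t),\qquad s=-\log\tau .
\]
The equation for $w_a$, linearized at the constant $\kappa$, has the generator
\[
\mathcal L=\partial_y^2-\tfrac12y\partial_y+1 .
\]
This operator is self-adjoint with compact resolvent in $L^2(d\mu)$, $d\mu=e^{-y^2/4}dy$. Its eigenvalues are $1-m/2$, $m\ge0$. The eigenfunction $h_m$ is a monic Hermite polynomial with $m$ simple real zeros.

We rely on four theorems.

\head{(A) Universal bound} \cite[Theorem 3.1]{PQS}. Every nonnegative classical solution of $u_t=u_{xx}+u^p$ on $\R\times(0,T)$ satisfies $u\le C(t^{-\beta}+\tau^{-\beta})$, with $C$ depending only on $p$.

\head{(B) Liouville theorem} \cite{MZ2}. A nonnegative solution on $\R\times(-\infty,0)$ with $u\le C|t|^{-\beta}$ does not depend on $x$.

\head{(C) Classification} \cite{HV1,HV2,HV3}; see also \cite{FK,V}. Let $u_0\in X$ and $T=T(u_0)<\infty$. The blow-up points are isolated. At each of them there are $k\ge1$ and $\alpha>0$ such that \eqref{profile} holds and, in $C^1_{loc}(\R)$,
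\begin{equation}\label{inner}
\lim_{s\to\infty}\frac{w_a(\cdot,s)-\kappa}{\epsilon_k(s)}=-\alpha h_{2k},\qquad
\epsilon_1=\frac1s,\quad \epsilon_k=e^{(1-k)s}\ \ (k>1).
\end{equation}

\head{(D) Sturm's theorem} \cite{An}; see also \cite{Ma}. Let $\phi$ be a bounded solution of $\phi_t=\phi_{xx}+V\phi$ on $I\times(t_0,t_1]$, continuous up to $t_0$, with $V$ bounded and $\phi(\cdot,t_0)\not\equiv0$. Here $I$ is $\R$, or a compact interval at whose ends $\phi$ never vanishes. Then the number of zeros of $\phi(\cdot,t_1)$, multiple zeros being counted twice, is at most the number of sign changes of $\phi(\cdot,t_0)$. Also, an alternating sequence of signs taken by $\phi(\cdot,t_1)$ is taken, in the same order, by $\phi(\cdot,t_0)$.

\gap
By (D), if $\phi(\cdot,t_0)$ has finitely many sign changes, then multiple zeros occur at only finitely many times. The difference of two solutions $\tilde u,u$ of the nonlinear equation satisfies an equation of this type, with
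\begin{equation}\label{pot}
V=p\int_0^1\big(u+z(\tilde u-u)\big)^{p-1}dz .
\end{equation}

We also use the standard facts that $u(\cdot,t)\in X$ and that, for $0<t<T(u_0)$, it depends continuously on $u_0$ in the $C^1$ norm. The map $T:X\to(0,\infty]$ is continuous. Lower semicontinuity is part of the local theory. If $u_0^m\to u_0$ and $T(u_0^m)\ge T'>T(u_0)$, then (A) bounds the solutions uniformly near the time $T(u_0)$, which is impossible.

\gap
Let us now explain why polynomials appear. The function $v=\beta u^{1-p}$ tends to zero where $u$ blows up, and it satisfies
\begin{equation}\label{veq}
v_t=v_{xx}+p\,\frac{u_x}{u}\,v_x-1 .
\end{equation}
Without the two terms that come from diffusion, we would have $v=v_0-t$, and \eqref{normal} would hold with $v_0$ in place of $Q$. But diffusion displaces the minima and produces the logarithm in \eqref{ell}, so it cannot be dropped. We look instead for a description of a polynomial that refers only to its minima.

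Given $Q\in\cQ_n$, subtract its minimum $T$ and divide by $(x-a_1)^2$, where $a_1$ is a minimum point. Do the same with the quotient, and continue. This gives
\begin{equation}\label{horner}
Q=T+c_1\Pi_{D_1}+\dots+c_{n-1}\Pi_{D_{n-1}}+\Pi_{D_n},\qquad D_j=[a_1]+\dots+[a_j],
\end{equation}
with all $c_j\ge0$. For $n=2$, for instance, $Q=T+(x-a_1)^2(c_1+(x-a_2)^2)$. There is one nondegenerate minimum if $c_1>0$. If $c_1=0$ there are two, which merge into a quartic minimum when $a_1=a_2$.

Removing the terms $c_j\Pi_{D_j}$ one after another can be described as follows. At step $j$ we lower the coefficient of $x^{2j}$, and adjust the lower coefficients so as to keep the minimum value $T$ and the minima $D_j$. We stop when one more minimum appears; the coefficient has then dropped by $c_j$. This procedure makes sense for initial data, with ``blow-up point'' in place of ``minimum''. It produces numbers $T,a_j,c_j$, and we shall {\it define} $Q$ by \eqref{horner}.

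We must show that the adjustments exist and are unique. Both facts come from counting zeros, a method long used for one-dimensional blow-up \cite{CM,HV1}; the example with $k=2$ in \cite{HV2} is obtained by letting two maxima merge. A blow-up point of order $k$ absorbs exactly $2k$ zeros of $u-U_T$. Two solutions that share such a point must cross at least $2k$ times, and this gives uniqueness. For existence, we replace blow-up by the condition that $u=U_T$ at given points at a time $T-\sigma$. This is a nonlinear interpolation problem with at most one solution, so invariance of domain applies, as in Tornheim's theory of unisolvent families \cite{To}. Then we let $\sigma\to0$.

\section{The proof, near a given solution}

We work with data of the form
\begin{equation}\label{family}
u_0=g\,e^{-\omega P},\qquad P\in\cP_{2n}.
\end{equation}
For Theorem 1, $\omega=e^{-x^2}$ and $g\in X\setminus\{0\}$. For Theorem 2, $\omega=1$ and $g=e^{-x^{2n}}$. In both cases $u_0$ depends continuously on $(g,P)$. For fixed $g$, the data given by $P\ne P'$ are distinct, and their difference has the sign of $P'-P$ wherever it is nonzero.

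We write $T(P)$ and $D(P)$ for the blow-up time and divisor, suppressing $g$, and put
\[
\cF(T,D)=\{P\in\cP_{2n}:\ T(P)=T,\ D(P)\ge D\}.
\]
Everything that we need about the equation is contained in the following

\head{Proposition.} {\it Let $0<T<\infty$, and let $D$ have degree $j$, $1\le j\le n$.

{\rm(a)} If $P,P'\in\cF(T,D)$ and $P-P'\in\cP_{2j}$, then $P=P'$.

{\rm(b)} If $P,P'\in\cF(T,D)$ and $P-P'\in cx^{2j}+\cP_{2j}$ with $c>0$, then $D(P)=D$.

{\rm(c)} Let $j<n$, $T(P)=T$, $D(P)=D$ and $\varepsilon>0$. For all $c$ close enough to $0$ there is $q\in\cP_{2j}$ with $|q|\le\varepsilon$ and $P+cx^{2j}+q\in\cF(T,D)$.

{\rm(d)} Let $u_0^m\to u_0$ in $X$ and $T(u_0)<\infty$. For large $m$ the points of $D(u_0^m)$ stay in a bounded set. If $D^m\le D(u_0^m)$ and $D^m\to D'$, then $D'\le D(u_0)$. In particular, $\deg D(u_0^m)\le\deg D(u_0)$ for large $m$.}

\gap
We first deduce Theorem 1 from it.

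\head{Proof of Theorem 1.} Fix $g$. A {\it chain} of length $j\le n$ consists of a time $T<\infty$, points $a_1,\dots,a_j$ and polynomials $P_1,\dots,P_j$ such that, with $D_i=[a_1]+\dots+[a_i]$,
\begin{equation}\label{chain}
P_i\in\cF(T,D_i),\qquad P_i-P_{i+1}\in c_ix^{2i}+\cP_{2i},\quad c_i\ge0 .
\end{equation}
We only consider chains with $\deg D(P_i)\le n$ for all $i$. A chain is {\it complete} if $j=n$. To a complete chain we attach the polynomial $Q$ given by \eqref{horner}.

{\it Step 1: $Q$ describes the blow-up of $P_1$.} Let $j_1<\dots<j_r=n$ be the indices $i<n$ with $c_i>0$, together with $n$. If $c_i=0$, then $P_i=P_{i+1}$ by (a). If $c_i>0$, then $D(P_i)=D_i$ by (b). Also $D(P_n)=D_n$, by the bound on the degree. So the chain is constant on each of the blocks $(0,j_1],(j_1,j_2],\dots$, and on the $\nu$-th block the blow-up divisor is $D_{j_\nu}$.

On the other hand, by \eqref{horner}, $Q-T$ is $\Pi_{D_{j_1}}$ times a strictly positive polynomial. Thus $\min Q=T=T(P_1)$ and $D^*(Q)=D_{j_1}=D(P_1)$.

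{\it Step 2: $P_1$ and $Q$ determine each other.} Suppose first that $P_1$ is given. It determines $T$ and $D_{j_1}$. Let $j_1<n$. The next member $P_{j_1+1}$ belongs to $\cF(T,D_{j_1})$, has the same coefficients as $P_1$ in degrees above $2j_1$, and has a divisor different from $D_{j_1}$. By (a) and (b), only one polynomial has these properties. It determines $c_{j_1}$ and $D_{j_2}$. Continuing, we find all the nonzero terms of \eqref{horner}.

Suppose next that $Q$ is given. It determines $T$ and $D_{j_1}$. If $j_1<n$, the quotient $(Q-T)/\Pi_{D_{j_1}}$ has minimum $c_{j_1}$, and its divisor of minima is $D_{j_2}-D_{j_1}$. Continuing, we find all the $j_\nu$, $c_{j_\nu}$ and $D_{j_\nu}$. Now $P_n$ is the only element of $\cF(T,D_n)$, by (a). If $P_{j_\nu+1}$ is known, then \eqref{chain} gives the coefficients of $P_{j_\nu}$ in degrees $\ge2j_\nu$, and (a) gives $P_{j_\nu}$ itself. So we recover $P_1$.

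{\it Step 3: existence of complete chains.} By Lagrange interpolation, each datum near $\bar u_0$ has a unique representation \eqref{family} with $g\in X_0$, and $u_0\mapsto(g,P)$ is a local homeomorphism. By (d), there is a closed ball $B\subset\cP_{2n}$, centred at $0$, such that $T(P)<\infty$ and $\deg D(P)\le n$ for all $P\in B$ and all $g$ near $\bar u_0$.

We claim that if $(g,P_1)$ is close to $(\bar u_0,0)$, there is a complete chain in $B$ starting at $P_1$. Take $T=T(P_1)$ and any blow-up point $a_1$. Suppose that a chain of length $j<n$ has been constructed, and that $P_j\to0$ as $(g,P_1)\to(\bar u_0,0)$. The set
\begin{equation}\label{Gamma}
\Gamma=\{P\in\cF(T,D_j):\ P_j-P\in cx^{2j}+\cP_{2j}\ \mbox{for some }c\ge0\}
\end{equation}
contains $P_j$, and $\Gamma\cap B$ is compact by (d).

Moreover, $\Gamma\cap B$ shrinks to $\{0\}$ as $(g,P_1)\to(\bar u_0,0)$. To see this, take a sequence along which $D_j\to D$ and elements of $\Gamma\cap B$ converge to some $P_*$. By (d), both $0$ and $P_*$ belong to $\cF(\bar T,D)$ for $g=\bar u_0$, and $0-P_*\in cx^{2j}+\cP_{2j}$ with $c\ge0$. Since $\bar D$ has degree $n>j$, (b) excludes $c>0$. Then (a) gives $P_*=0$.

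Let $P_{j+1}$ be the element of $\Gamma\cap B$ with the largest $c$. It lies in the interior of $B$, so (c) shows that $D(P_{j+1})\ne D_j$. Choose $a_{j+1}$ with $D_j+[a_{j+1}]\le D(P_{j+1})$. This extends the chain and proves the claim.

{\it Step 4: continuity.} By Steps 2 and 3, $\Psi_g(P_1)=Q$ is well defined near $(\bar u_0,0)$, and it is injective in $P_1$. Let $(g^m,P_1^m)\to(g,P_1)$, and choose corresponding complete chains in $B$. By (d) and the continuity of the blow-up time, every subsequence has a further subsequence that converges to a complete chain starting at $P_1$. Its polynomial is $\Psi_g(P_1)$ by Step 2. Hence $\Psi$ is jointly continuous.

{\it Step 5: conclusion.} Let $B'\subset B$ be a small closed ball centred at $0$. By Step 1, $\Psi_{\bar u_0}(0)=\bar Q$. Since $\Psi_{\bar u_0}$ is continuous and injective, its Brouwer degree on $B'$ at $\bar Q$ is $\pm1$. The same holds for $\Psi_g$ at $Q$ when $g$ and $Q$ lie in small open neighbourhoods $\mathcal G$ and $\mathcal V$. So $\Psi_g(P)=Q$ has a unique solution $P$ in $B'$, and it lies in the interior. By compactness and uniqueness, this solution is continuous in $(g,Q)$. Thus $(g,P)\mapsto(\Psi_g(P),g)$ is a homeomorphism from an open neighbourhood of $(\bar u_0,0)$ onto $\mathcal V\times\mathcal G$. Step 1 gives \eqref{normal}. \qed

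\head{Proof of the Corollary.} Apply Theorem 1 at a point of $\cM_{\bf k}$. Since $Q$ has degree $2n$, the set $\cM_{\bf k}$ corresponds to the polynomials $T+\prod(x-a_i)^{2k_i}$, with $(T,a_1,\dots,a_r)$ near $(\bar T,\bar a_1,\dots,\bar a_r)$. This parametrization is an immersion, because $1$ and the $\Pi_{\bar D}/(x-\bar a_i)$ are linearly independent. Its image has dimension $r+1$ in the $2n$-dimensional space $\cQ_n$, and it reduces to a point when $T$ and the $a_i$ are fixed. This proves (a).

For $Q$ near $\bar Q$, the polynomial $Q-\min Q$ has $2k_i$ complex zeros near $\bar a_i$, so the condition in (b) is necessary. To see that it is sufficient, replace the factor $(x-\bar a_i)^{2k_i}$ of $\Pi_{\bar D}$ by
\[
\big((x-\bar a_i)^2+\varepsilon^2\big)^{k_i-\sum l_\nu}\prod(x-\bar a_i-\nu\varepsilon)^{2l_\nu},
\]
where $\nu$ runs over the $i$-th block, and let $\varepsilon\to0$. \qed

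\gap
The Proposition rests on four lemmas. The first collects estimates that are uniform in the data. Its part (a) is a weak form of the uniform ODE behaviour found by Merle and Zaag \cite{MZ2}.

\head{Lemma 1.} {\it Let $u_0\in X$, and let $T\le T(u_0)$ be finite and positive. The constants $\delta$ and $R_0$ below do not depend on $u_0$ or $T$.

{\rm(a)} For $\eta>0$ there is $\delta>0$ such that $\tau^{\beta+1/2}|u_x|+\tau^{\beta+1}|u_{xx}|\le\eta$ when $\tau\le\delta T$.

{\rm(b)} For $0<\lambda<1$ there is $\delta>0$ such that, if $T-t_0\le\delta T$ and $u(x,t_0)\le\lambda U_T(t_0)$, then $u(x,t)\le\lambda U_T(t)$ for $t_0\le t<T$.

{\rm(c)} For $L>0$ there is $\delta>0$ such that, if $T=T(u_0)$ and $0<T-t\le\tau_0\le\delta T$, then $u(\cdot,t)\ge\frac\kappa4\tau_0^{-\beta}$ on some interval of length $L\sqrt{\tau_0}$.

{\rm(d)} There is $R_0$ such that, if $u_0\le\frac14U_T(0)$ for $|x-x_0|\le R_0\sqrt T$, then $u(x_0,t)\le\frac12U_T(t)$ for $0\le t<T$.}

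\gap
When $T=T(u_0)$, a point $x_0$ as in (d) is not a blow-up point, by \eqref{inner}. So the blow-up set is bounded, and it is finite by (C). It is nonempty, because $\max u(\cdot,t)\ge U_T(t)$ by comparison, and (d) confines the maximum points to a bounded set. The next lemma identifies the order with a number of zeros.

\head{Lemma 2.} {\it Let $T=T(u_0)<\infty$ and $D(u_0)=\sum k_i[a_i]$. There is $R$ such that, for all $t$ close to $T$, the function $u(\cdot,t)-U_T(t)$ has exactly $2k_i$ zeros, all simple, in the interval $|x-a_i|\le R\sqrt\tau$, and is negative outside these intervals.}

\gap
Conversely, zeros that survive until just before $T$ force blow-up in the limit.

\head{Lemma 3.} {\it Let $u_0^m\to u_0$ in $X$. Let $t_m<T_m$ both tend to $T\in(0,\infty)$, and suppose that, for some fixed $\theta\in(0,1]$,
\begin{equation}\label{room}
T(u_0^m)-t_m\ge\theta(T_m-t_m).
\end{equation}
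Suppose that $u^m(\cdot,t_m)-U_{T_m}(t_m)$ vanishes at $2j\ge2$ distinct points which, as a divisor, converge to $2D$. Then $T(u_0)=T$ and $D(u_0)\ge D$.}

\gap
The last lemma bounds the number of crossings of two solutions from below.

\head{Lemma 4.} {\it Let $u_0\ne\tilde u_0$ in $X$ have the same finite blow-up time. Let $D$ be the coefficientwise minimum of $D(u_0)$ and $D(\tilde u_0)$, and let $j=\deg D$. Then $\tilde u_0-u_0$ changes sign at least $2j$ times. If $D(\tilde u_0)\ne D$, it takes the signs $+,-,\dots,-,+$ at some $2j+1$ points, from left to right.}

\head{Proof of the Proposition.} In (a), if $P\ne P'$, the difference of the data changes sign at most $2j-1$ times. This contradicts Lemma 4.

In (b), let $\tilde u_0$ and $u_0$ be the data given by $P$ and $P'$. Their difference changes sign at most $2j$ times, so by Lemma 4 the minimum of the two divisors is $D$. If $D(P)\ne D$, Lemma 4 shows that $P'-P$ takes the signs $+,-,\dots,+$ at $2j+1$ points. This is impossible for a polynomial of degree $2j$ with negative leading coefficient.

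In (d), the boundedness follows from Lemma 1(d), since the $u_0^m$ are uniformly small at infinity. For the second statement, apply Lemma 3 with $T_m=T(u_0^m)$ and $\theta=1$. By Lemma 2, we may take $t_m$ so close to $T_m$ that the required zeros lie within $1/m$ of the points of $D^m$. The third statement follows from the first two.

It remains to prove (c). Let $u^{c,q}$ be the solution given by $P+cx^{2j}+q$, let $T(c,q)$ be its existence time, and let $u=u^{0,0}$. By Lemma 2 there is $t_0<T$ such that $u(\cdot,t_0)-U_T(t_0)$ has exactly $2j$ zeros, all simple. This function tends to $-U_T(t_0)$ at infinity. After decreasing $\varepsilon$, we may therefore assume that $T(c,q)>t_0$ and that $u^{c,q}(\cdot,t_0)-U_T(t_0)$ has exactly $2j$ zeros, whenever $|c|,|q|\le\varepsilon$.

For small $\sigma>0$, let $N_\sigma$ be the set of the $2j$ zeros of $u(\cdot,T-\sigma)-U_T(T-\sigma)$. It is contained in the disjoint intervals $|x-a_i|\le R\sqrt\sigma$. For $0<\eta\le\varepsilon$, let $S_\sigma$ be the set of $(c,q)$ with $|c|\le\eta$, $|q|\le\varepsilon$, $T(c,q)>T-\sigma$ and
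\begin{equation}\label{interp}
u^{c,q}(x,T-\sigma)=U_T(T-\sigma)\qquad\mbox{for all }x\in N_\sigma .
\end{equation}
It contains $(0,0)$.

We first show that $S_\sigma$ is compact. If $(c,q)\in S_\sigma$, then by (D) the points of $N_\sigma$ are the only zeros of $u^{c,q}-U_T$ at time $T-\sigma$, and they are simple. Each interval $|x-a_i|\le R\sqrt\sigma$ contains an even number of them, so $u^{c,q}<U_T$ outside these intervals at that time. Define $\theta$ by $\theta^{-\beta}=8$. We claim that, for small $\sigma$,
\begin{equation}\label{later}
T(c,q)\ge T-\sigma+\theta\sigma\qquad\mbox{on }S_\sigma .
\end{equation}
Otherwise, apply Lemma 1(c) to $u^{c,q}$ with $t=T-\sigma$, $\tau_0=\theta\sigma$ and $L=3R/\sqrt\theta$. It gives $u^{c,q}(\cdot,T-\sigma)\ge2U_T(T-\sigma)$ on an interval of length $3R\sqrt\sigma$, a contradiction. By \eqref{later} and the continuity of the blow-up time, $S_\sigma$ is closed, hence compact.

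By \eqref{later}, Lemma 3 applies to any convergent sequence of points of $S_{\sigma_m}$ with $\sigma_m\to0$, taking $T_m=T$ and $t_m=T-\sigma_m$. The limit $(c,q)$ of such a sequence thus satisfies
\begin{equation}\label{limit}
P+cx^{2j}+q\in\cF(T,D).
\end{equation}
If $c=0$, (a) forces $q=0$. It follows that we can fix $\eta$ so small that, for all small $\sigma$, no point of $S_\sigma$ has $|q|=\varepsilon$.

Now consider, on the open set $\{T(c,q)>T-\sigma\}\subset\R^{2j+1}$, the continuous map
\[
(c,q)\mapsto\Big(c,\ \big(u^{c,q}(x,T-\sigma)\big)_{x\in N_\sigma}\Big)\in\R^{2j+1}.
\]
It is injective: if $q\ne q'$, then $u^{c,q}-u^{c,q'}$ has at most $2j-1$ zeros at positive times, by (D). By invariance of domain it is an open map. Hence the projection of $S_\sigma$ to the $c$-axis is open in $[-\eta,\eta]$. The projection is also compact and contains $0$, so it is all of $[-\eta,\eta]$. For fixed $c$ in this interval, let $\sigma\to0$ and use \eqref{limit}. \qed

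\gap
We turn to the proofs of Lemmas 1--4.

\head{Proof of Lemma 1.} If (a) failed, it would fail for solutions $u^m$ at points $(x_m,T_m-\tau_m)$ with $\tau_m/T_m\to0$. The rescaled solutions
\[
\tau_m^\beta u^m(x_m+\sqrt{\tau_m}\,x,\ T_m+\tau_mt)
\]
are bounded by $C|t|^{-\beta}$ for $-T_m/2\tau_m<t<0$, by (A). By parabolic regularity, a subsequence converges locally, with two $x$-derivatives, to a solution as in (B). The limit does not depend on $x$, which gives a contradiction at $(0,-1)$.

For (b), note that at a point where $u=\lambda U_T$,
\[
\partial_t(u-\lambda U_T)=u_{xx}-(\lambda-\lambda^p)\kappa^p\tau^{-\beta-1}.
\]
This is negative for $\tau\le\delta T$, by (a).

For (c), we have $\max u(\cdot,T-\tau_0)\ge\kappa\tau_0^{-\beta}$. By (a), $u(\cdot,T-\tau_0)\ge\frac\kappa2\tau_0^{-\beta}$ on an interval of length $(L+2)\sqrt{\tau_0}$. Now $u$ is a supersolution of the heat equation. At times up to $\tau_0$, the heat kernel gives mass at least ${\rm erf}(1/2)>1/2$ to $[-\sqrt{\tau_0},\sqrt{\tau_0}]$. The claim follows.

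For (d), we may scale so that $T=1$ and $x_0=0$. Let $\delta$ be given by (b) with $\lambda=1/2$, and let $A^{-\beta}=1/4$. Then $U_A\le\frac14U_1$, with equality at $t=0$. For $0<t\le1-\delta$, (A) shows that $\phi=u-U_A$ satisfies
\[
\phi\le C_1t^{-\beta},\qquad \phi_t=\phi_{xx}+V\phi,\qquad 0\le V\le C_2/t,
\]
with $C_1,C_2$ depending only on $p$. Also, $V$ is bounded. The function $G=t^{-\beta}e^{-x^2/8t}$ satisfies
\[
G_t-G_{xx}=\frac1t\Big(\frac14-\beta+\frac{x^2}{16t}\Big)G\ge\frac{C_2}tG\qquad\mbox{for }x\ge Y\sqrt t,
\]
if $Y$ is large. Take $R_0>Y$. On the region $|x|\le R_0-Y\sqrt t$, $0<t\le1-\delta$, the maximum principle gives
\[
\phi\le C_1e^{Y^2/8}\big(G(R_0-x,t)+G(R_0+x,t)\big),
\]
because this holds on the lateral boundary and $\phi\le0$ initially. For $R_0$ large, the right side is at most $\kappa/4$ at $x=0$. So $u(0,t)\le\frac12U_1(t)$ for $t\le1-\delta$, and (b) covers the remaining times. \qed

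\head{Proof of Lemma 2.} Take $R$ larger than all zeros of the $h_{2k_i}$, with $R\ge4k_i+4$ for all $i$. The statement about the intervals $|x-a_i|\le R\sqrt\tau$ follows from \eqref{inner}. Outside any fixed neighbourhood of the blow-up set, $u<U_T$ for $t$ near $T$. This follows from Lemma 1(d) for large $|x|$, and from the local boundedness of $u$ elsewhere.

It remains to treat the region between these two. We may take $a_i=0$ and $x>0$, and we write $k=k_i$, $\ell=\ell_k$. By \eqref{profile} there are $\lambda<1$ and $\lambda'>0$ such that, for $t_0\le t<T$ with $t_0$ close to $T$,
\[
u(\ell(t),t)\le\lambda U_T(t),\qquad u(\cdot,t)\ge\lambda'U_T(t)\ \mbox{ on }[0,\ell(t)].
\]
Since $\ell$ decreases, Lemma 1(b) gives $u\le\lambda U_T$ for $\ell(t)\le x\le\ell(t_0)$.

We are left with $\Omega=\{R\sqrt\tau\le x\le\ell(t),\ t_0\le t<T\}$. There we must show that $\psi=\beta u^{1-p}-\tau$ is positive for $t$ near $T$. By \eqref{veq},
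\[
H\psi\equiv\psi_t-\psi_{xx}-B\psi_x=0,\qquad B=pu_x/u .
\]
By Lemma 1(a), $|B|\le\frac12\tau^{-1/2}$ in $\Omega$ if $t_0$ is close to $T$. Put $m=2k+1$, $K=2m+1$ and $r_\pm=x\pm K\sqrt\tau$. In $\Omega$ we have $\sqrt\tau\le r_-\le r_+\le2\ell$, and
\begin{align*}
Hr_+^{m}&=mr_+^{m-1}\Big(-\frac K{2\sqrt\tau}-\frac{m-1}{r_+}-B\Big)\le0,\\
Hr_-^{m+1}&=(m+1)r_-^{m}\Big(\frac K{2\sqrt\tau}-\frac m{r_-}-B\Big)\ge0 .
\end{align*}
On the side $x=R\sqrt\tau$, \eqref{inner} gives $\psi\ge C^{-1}\tau\epsilon_k(s)$, while $r_+^m=C\tau^{k+1/2}=o(\tau\epsilon_k(s))$. On the side $x=\ell$, we have $\psi\ge(\lambda^{1-p}-1)\tau$, while $r_+^m=o(\tau)$. So $\psi\ge r_+^m$ on both sides, if $t_0$ is close to $T$.

Now choose $M>0$ so large that $\psi\ge r_+^m-Mr_-^{m+1}$ at $t=t_0$. By the maximum principle, this inequality holds throughout $\Omega$. Hence $\psi\ge r_+^m(1-2M\ell)$, which is positive for $t$ near $T$. \qed

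\head{Remark.} If $a$ is the only blow-up point, \eqref{profile} is uniform on $\R$. Indeed, given $\lambda\in(0,1)$, take $K$ so large that the right side of \eqref{profile} is less than $\lambda\kappa$ at $\xi=K$. As above, $u\le\lambda U_T$ for $K\ell(t)\le|x-a|\le K\ell(t_0)$. The same bound holds for large $|x|$, by Lemma 1(b), since $u(\cdot,t_0)$ vanishes at infinity. On the remaining compact set $u$ is bounded.

\head{Proof of Lemma 3.} By continuity, $T(u_0)\ge T$. If the inequality were strict, $u^m(\cdot,t_m)$ would be bounded; but it takes the value $U_{T_m}(t_m)\to\infty$. So $T(u_0)=T$.

Let $a$ be a point of $D$, and let $k\ge0$ be its coefficient in $D(u_0)$. Let $I$ be a compact interval centred at $a$ that contains no other blow-up point of $u$. Put
\[
\lambda=\theta^\beta/2,\qquad T_m'=t_m+\theta(T_m-t_m).
\]
Then $T_m'\le T(u_0^m)$ by \eqref{room}, and $\lambda U_{T_m'}(t)\le\frac12U_{T_m}(t)$ for $t\le t_m$.

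Fix $t_0$ so close to $T$ that $T-t_0<\delta T$, with $\delta$ from Lemma 1(b), and that $u(\cdot,t_0)<\lambda U_T(t_0)$ at the ends of $I$. By Lemma 2 we may also assume that $u(\cdot,t_0)-U_T(t_0)$ has exactly $2k$ zeros in $I$, all simple. For large $m$, it follows that $u^m(\cdot,t_0)<\lambda U_{T_m'}(t_0)$ at the ends of $I$, and that $u^m(\cdot,t_0)-U_{T_m}(t_0)$ has exactly $2k$ zeros in $I$.

By Lemma 1(b), applied with the time $T_m'$, we have $u^m\le\frac12U_{T_m}$ at the ends of $I$ for $t_0\le t\le t_m$. So, by (D), $u^m-U_{T_m}$ has at most $2k$ zeros in $I$ at time $t_m$. The coefficient of $a$ in $D$ is therefore at most $k$. \qed

\head{Proof of Lemma 4.} The difference $\phi=\tilde u-u$ is small near the common blow-up points, but we have no lower bound on it there, so we cannot count its zeros directly. Instead we show that a small perturbation of $\phi$ has whatever signs we wish. This uses the following fact about linear equations.

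\head{Lemma 5.} {\it Let $V$ be locally H\"older continuous on $\R\times[T/2,T)$, with $\tau|V|$ bounded. Let $a_1,\dots,a_r$ be distinct points such that $\tau V(a_i+y\sqrt\tau,t)\to\nu_i$ as $t\to T$, locally uniformly in $y$. Let $Y_i\subset\R$ have $m_i\ge1$ elements, and put
\[
\gamma_i=\frac{m_i}2-\nu_i-\frac14 .
\]
There is a finite-dimensional space $E\subset C_0^\infty(\R)$ with the following property. For each $t_0$ close to $T$, there are a constant $C$ and times $t_l=T-\tau_l\to T$ such that, for any $l$ and any numbers $\xi_{iy}$, some solution of $\zeta_t=\zeta_{xx}+V\zeta$, bounded on $[t_0,t_l]$, satisfies}
\begin{gather*}
\zeta(\cdot,t_0)\in E,\qquad\|\zeta(\cdot,t_0)\|_{C^1}\le C\max|\xi_{iy}|,\\
\zeta(a_i+y\sqrt{\tau_l},t_l)=\tau_l^{\gamma_i}\xi_{iy}\qquad(y\in Y_i,\ 1\le i\le r).
\end{gather*}

We may assume that $\phi(\cdot,0)$ has finitely many sign changes. By (D), we can choose $t_0$ as close to $T$ as we like so that $\phi(\cdot,t_0)$ has finitely many zeros, all simple. If $\zeta(\cdot,t_0)\in E$ is small, then $(\phi+\zeta)(\cdot,t_0)$ has the same sequence of signs as $\phi(\cdot,t_0)$. Applying (D) twice, we conclude that {\it any alternating sequence of signs taken by $\phi+\zeta$ at a later time is also taken by $\phi(\cdot,0)$}.

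Write $D=\sum k_i[a_i]$. The potential \eqref{pot} is $O(1/\tau)$ by (A). By \eqref{inner} it satisfies the hypothesis of Lemma 5 at $a_i$, with $\nu_i=p\kappa^{p-1}=\beta+1$. Take any set $Y_i$ with $m_i=2k_i$ elements, so that $\gamma_i=k_i-\beta-\frac54$. Both solutions have order at least $k_i$ at $a_i$. Hence \eqref{inner} gives, for $y\in Y_i$,
\[
\phi(a_i+y\sqrt\tau,t)=O(\tau^{k_i-1-\beta})=O(\tau^{\gamma_i+1/4}).
\]
Choose
\begin{equation}\label{xi}
\xi_{iy}=-\tau_l^{-\gamma_i}\phi(a_i+y\sqrt{\tau_l},t_l)\pm\tau_l^{1/4},
\end{equation}
with arbitrary signs. These numbers tend to $0$, so $\zeta(\cdot,t_0)$ is small for large $l$. At time $t_l$, the function $\phi+\zeta$ has the chosen signs at the $2j$ points $a_i+y\sqrt{\tau_l}$. Thus $\phi(\cdot,0)$ takes both alternating sequences of length $2j$, and so it changes sign at least $2j$ times.

Suppose now that $D(\tilde u_0)\ne D$. Then there is a point $a$ whose coefficient in $D(\tilde u_0)$ exceeds its coefficient $k\ge0$ in $D(u_0)$. If $k=0$, then $\phi(a,t)\to+\infty$, and the hypothesis of Lemma 5 holds at $a$ with $\nu=\beta$; we take $Y=\{0\}$. If $k\ge1$, then \eqref{inner} gives
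\[
\phi(a+y\sqrt\tau,t)=\tau^{-\beta}\epsilon_k(s)\big(\alpha h_{2k}(y)+o(1)\big),\qquad\alpha>0,
\]
and we take for $Y$ a set of $2k+1$ points at which $h_{2k}$ has the signs $+,-,\dots,+$. In both cases we put $\xi=0$ on $Y$, so that $\phi+\zeta$ keeps the signs of $\phi$ there.

At the other points of $D$ we use \eqref{xi}. We choose the signs $+,-,\dots,+,-$ at those to the left of $a$, and $-,+,\dots,-,+$ at those to the right. Together these form the sequence $+,-,\dots,+$ of length $2j+1$. \qed

\head{Proof of Lemma 5.} We use an invariant cone. Put $Z_i(y,s)=\tau^{-\gamma_i}\zeta(a_i+y\sqrt\tau,t)$. Then
\[
\partial_sZ_i=\Big(\mathcal L+\frac{m_i}2-\frac54+W_i\Big)Z_i,\qquad W_i=\tau V-\nu_i,
\]
where $W_i$ is bounded and tends to $0$ locally uniformly. We regard $Z=(Z_1,\dots,Z_r)$ as an element of $L^2(d\mu)^r$. Let $\pi_+$ be the orthogonal projection onto the vectors whose $i$-th component lies in $\cP_{m_i}$, and let $\pi_-=1-\pi_+$.

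Let $S(s)$ be the evolution operator from $s$ to $s+1$, and let $S$ be the same operator for $W_i=0$. The generator of $S$ has eigenvalues $\ge1/4$ on the range of $\pi_+$, and $\le-1/4$ on the range of $\pi_-$. Moreover $\|S(s)-S\|\to0$. Indeed, for $0<\sigma\le1$ the operator $e^{\sigma\mathcal L}$ is compact, and multiplication by $W_i(\cdot,s+\sigma)$ tends strongly to $0$. So their product tends to $0$ in norm, and Duhamel's formula and dominated convergence give the claim.

Let $s_l=-\log(T-t_0)+l$, $Z^l=Z(s_l)$ and $e_l=\|S(s_l)-S\|$. Take $t_0$ so close to $T$ that $2e_l\le1-e^{-1/4}$ for all $l\ge0$. If $\rho_l=\|\pi_-Z^l\|/\|\pi_+Z^l\|\le1$, then
\begin{gather*}
\|\pi_+Z^{l+1}\|\ge(e^{1/4}-2e_l)\|\pi_+Z^l\|\ge\|\pi_+Z^l\|,\\
\rho_{l+1}\le e^{-1/4}\rho_l+2e_l\le1 .
\end{gather*}
So, among solutions with $\rho_0\le1$, the norm $\|\pi_+Z^l\|$ is nondecreasing and $\rho_l\to0$ uniformly.

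Let $E$ consist of the functions $\sum\chi_iq_i$ with $q_i\in\cP_{m_i}$. Here the $\chi_i$ are fixed smooth cut-offs with disjoint supports, and $\chi_i=1$ near $a_i$. Let $\zeta(\cdot,t_0)\in E$ and $\tau_0=T-t_0$. Then $Z^0$ differs from the vector of polynomials $\tau_0^{-\gamma_i}q_i(a_i+y\sqrt{\tau_0})$ only for $|y|\ge C^{-1}\tau_0^{-1/2}$. The norm of the difference is at most $Ce^{-1/(C\tau_0)}\max|q_i|$. The norm of the vector of polynomials is at least a fixed power of $\tau_0$ times $\max|q_i|$. Hence, for $t_0$ close to $T$, every nonzero element of $E$ has $\rho_0\le1$ and
\[
\|\zeta(\cdot,t_0)\|_{C^1}\le C(t_0)\|\pi_+Z^0\|\le C(t_0)\|\pi_+Z^l\| .
\]

Interior parabolic estimates bound the $C^1$ norm of $Z^l$ on a compact set by $C\|Z^{l-1}\|\le2C\|\pi_+Z^l\|$. Since $\rho_l\to0$, it follows that $\pi_-Z^l=o(\|\pi_+Z^l\|)$ uniformly on compact sets. An element of $\cP_{m_i}$ is determined by its values on $Y_i$. So, for large $l$,
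\[
\|\zeta(\cdot,t_0)\|_{C^1}\le C\max_{i,\ y\in Y_i}|Z_i(y,s_l)| .
\]
The linear map from $E$ to these values is thus injective. It is bijective because $\dim E=\sum m_i$, and the last inequality bounds its inverse. \qed

\section{The proof, in the large}

We now take $\omega=1$ and $g=e^{-x^{2n}}$ in \eqref{family}. For any $T$, the function $u_0-U_T(0)$ has at most $2n$ zeros. So (D) and Lemma 2 give $\deg D(P)\le n$ whenever $T(P)<\infty$, and Steps 1 and 2 in the proof of Theorem 1 apply to all complete chains. The restriction to a small ball is replaced by an a priori bound.

\head{Lemma 6.} {\it Let $P^m\in\cF(T_m,D^m)$, where $T_m\to T\in(0,\infty)$, the divisors $D^m$ have degree $j\ge1$, and their points stay bounded. If $j<n$, assume that the coefficients of $P^m$ in degrees above $2j$ are bounded, and that the coefficient of $x^{2j}$ is bounded above. Then $P^m$ is bounded.}

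\head{Proof of Theorem 2.} The set $\mathcal B=\{P:T(P)<\infty\}$ is open. It contains the large negative constants, since otherwise the bound $u(\cdot,t)\ge e^{t\partial_x^2}u_0$ would contradict (A).

Every $P_1\in\mathcal B$ starts a complete chain. Indeed, given a chain of length $j<n$, the set $\Gamma$ in \eqref{Gamma} is closed, and it is bounded by Lemma 6. Let $P_{j+1}$ be its element with the largest $c$. By part (c) of the Proposition, $D(P_{j+1})\ne D_j$, and the chain extends. We obtain an injective map $\Psi$, satisfying \eqref{normal}, from $\mathcal B$ to the set $\cQ_n^+$ of strictly positive elements of $\cQ_n$.

To see that $\Psi$ is continuous, let $P_1^m\to P_1\in\mathcal B$, and choose complete chains starting at $P_1^m$. If $P_j^m$ converges along a subsequence, the points of $D_j^m$ stay bounded, by part (d) of the Proposition. Then $P^m_{j+1}$ is bounded, by \eqref{chain} and Lemma 6. By induction, every subsequence has a further subsequence along which the whole chain converges, and we conclude as in Step 4.

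By invariance of domain, $\Psi$ is a homeomorphism onto an open subset of $\cQ_n^+$. Since $\cQ_n^+$ is convex, it remains to show that the image is closed in $\cQ_n^+$.

Let $Q^m=\Psi(P_1^m)\to Q\in\cQ_n^+$. Then $T_m=\min Q^m\to\min Q>0$. The numbers $a_j^m$ and $c_j^m$ are bounded. Indeed, $a_1^m$ is a minimum point of $Q^m$. The monic polynomial $(Q^m-T_m)/(x-a_1^m)^2$ therefore has bounded coefficients; its minimum is $c_1^m$, attained at $a_2^m$; and so on.

Lemma 6 with $j=n$ now shows that $P_n^m$ is bounded. If $P^m_{j+1}$ is bounded, then so are the coefficients of $P_j^m$ in degrees $\ge2j$, by \eqref{chain}, and Lemma 6 bounds $P_j^m$. So a subsequence of $P_1^m$ converges to some $P_1$. By continuity, $T(P_1)=\min Q<\infty$ and $\Psi(P_1)=Q$.

The last statement of the Theorem follows because, when $\deg D=n$, the only $Q\in\cQ_n$ with minimum $T$ and $D^*(Q)=D$ is $T+\Pi_D$. \qed

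\head{Proof of Lemma 6.} If the claim fails, then along a subsequence $|P^m|\to\infty$ and $P^m/|P^m|\to P\ne0$. By assumption, $\deg P\le2j$ and the coefficient of $x^{2j}$ in $P$ is not positive.

If $P$ were negative somewhere, $u_0^m$ would tend to infinity uniformly on an interval. Then the maximum of $u^m(\cdot,T/2)\ge e^{(T/2)\partial_x^2}u_0^m$ would tend to infinity, contrary to (A). Hence $P\ge0$, and so $\deg P\le2j-2$.

Choose $L$ such that the points of all the $D^m$ lie in $(-L,L)$, and such that $P>0$ within distance $R_0\sqrt{2T}$ of $\pm L$. On these two intervals $u_0^m\to0$ uniformly. By Lemma 1(d), for large $m$,
\[
u^m(\pm L,t)<U_{T_m}(t),\qquad0\le t<T_m .
\]
The zeros of $u_0^m-U_{T_m}(0)$ are those of the polynomial
\[
|P^m|^{-1}\big(x^{2n}+P^m+\log U_{T_m}(0)\big),
\]
which converges to $P$. For large $m$, its derivative of order $\deg P$ does not vanish on $[-L,L]$. By Rolle's theorem it has at most $2j-2$ zeros there. By (D), $u^m(\cdot,t)-U_{T_m}(t)$ then has at most $2j-2$ zeros in $[-L,L]$ for all $t<T_m$. But Lemma 2 gives at least $2j$ such zeros for $t$ close to $T_m$, a contradiction. \qed

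\end{document}
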